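\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\oo}{\operatorname{o}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{propositionalph}[theoremalph]{Proposition}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
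\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Weil ground states and the Riemann Hypothesis]{Ground States of the Weil Quadratic Form,\\ Nonclassical Weyl Laws, and the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Connes, Consani and Moscovici have proposed to obtain the Dirac operator of the zeta zeros from the ground states of Weil's quadratic form on the intervals $[\lambda^{-1},\lambda]$. Their strategy for the Riemann Hypothesis (RH) has two missing steps: the ground state should be simple and even, and its Fourier transform should converge to Riemann's $\Xi$-function. We prove that the first step alone implies RH, and that either half of it suffices: if RH fails, then the lowest even and odd eigenvalues cross for arbitrarily large $\lambda$. The proof rests on a complete monotonicity property of the quadrature measures attached to ground states. In the converse direction, we derive both steps from RH together with a polynomial lower bound for $|\zeta'(\rho)|$. Under this hypothesis the lowest eigenvalue is $\lambda^{\OO(1)}e^{-4\pi\lambda^2}$, and the approximate spectrum matches the zeta zeros one by one, with exponentially small errors, up to height $(1-\delta)4\pi\lambda^2$. We also show that the two steps force all the zeta zeros to be simple, and we determine the weak Lorentz ideals in which the inverses of the approximate Dirac operators converge.
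\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $\Xi(z)=\xi(\frac12+iz)$. Let $Z$ be the set of zeros of $\Xi$, counted with multiplicity. The Riemann Hypothesis (RH) says that $Z$ is real. In that case we write $Z=\{\pm\gamma_j\}$ with $0<\gamma_1\leq\gamma_2\leq\cdots$, and $Z$ is the spectrum of a selfadjoint ``Dirac operator'' $\sD$ (see~\cite{Co24}). This operator is a principal motivation for the integration theory on weak Lorentz ideals of Ponge--Tian~\cite{PT1,PT2}. It obeys the nonclassical Weyl law
\begin{equation}\label{eq:weyl}
 \mu_j\big(\sD^{-1}\big)\sim\frac1\pi\,g(j),\qquad g(t):=(t+1)^{-1}\log(t+2),
\end{equation}
where $\mu_j$ denotes singular values. Hence $|\sD|^{-1}$ is spectrally measurable in the ideal $\sL_g$, with noncommutative integral $1/\pi$ (see~\cite[Proposition~6.2]{PT1}).

In that work the existence of $\sD$ is an assumption. The underlying problem is to construct $\sD$ from the primes, and so to understand why its spectrum is real and where~(\ref{eq:weyl}) comes from. Connes--Consani--Moscovici~\cite{CCM} and Connes~\cite{Co26} have proposed such a construction, subject to two conjectures. This paper examines how these conjectures are related to RH.

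\subsection{The Weil quadratic form and its ground states}
Let $\lambda=e^a$. We work in the logarithmic variable, so that $[\lambda^{-1},\lambda]$ becomes $[-a,a]$, and we set $\hat f(z)=\int f(x)e^{izx}dx$. The \emph{Weil quadratic form} is
\begin{equation*}
 Q(f)=\sum_{\gamma\in Z}\hat f(\gamma)\overline{\hat f(\bar\gamma)}.
\end{equation*}
By the explicit formula, its restriction to $L^2(-a,a)$ can be computed from the primes $p\leq\lambda^2$. This restriction is bounded below and has discrete spectrum. Let $\eps(a)$ be its lowest eigenvalue. A corresponding unit eigenvector is called a \emph{ground state}. We have $\eps(a)=\min\{\eps^+(a),\eps^-(a)\}$, where $\eps^+(a)$ and $\eps^-(a)$ are the lowest eigenvalues on even and on odd functions. Weil's criterion states that RH holds if and only if $\eps(a)\geq0$ for all $a$ (see~\cite{Bo,We,Yo}).

Connes--van Suijlekom~\cite{CvS} proved that if $\eps(a)$ is simple with an even ground state $f_a$, then all the zeros of $\hat f_a$ are real. We then denote the positive ones by $z_1(a)\leq z_2(a)\leq\cdots$. After a finite-dimensional truncation of $Q$, these zeros form the spectrum of the Dirac operator of a spectral triple~\cite{CCM}. Numerically they are extremely close to the zeta zeros. For $\lambda^2=13$ the error is about $2.5\cdot10^{-55}$ for the first zero and $10^{-3}$ for the fiftieth. The two missing steps of~\cite[\S\S7--8]{CCM} ask for the following.
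\begin{itemize}
 \item[(I)] The eigenvalue $\eps(a)$ is simple and its ground state $f_a$ is even.
 \item[(II)] As $a\to\infty$, the function $\hat f_a$ converges to a non-zero multiple of $\Xi$.
\end{itemize}
Together they imply RH, by Hurwitz's theorem. Property~(I) is known for small $a$ by Suzuki~\cite[Theorem~1.4]{Su1}, and has been certified at $a=0.8$ by Zhu~\cite{Zh}.

\subsection{Parity of the ground state and RH}
Property~(I) mentions neither the sign of $\eps(a)$ nor the function $\Xi$. Our main result is that it nevertheless implies RH by itself.

\begin{theoremalph}[see \S\ref{sec:proofA}]\label{thm:A}
If RH fails, then $\eps^+(a)-\eps^-(a)$ takes both positive and negative values for arbitrarily large $a$. Consequently, each of the following conditions implies RH:
\begin{enumerate}
 \item[(i)] The eigenvalue $\eps(a)$ is simple for all large $a$.
 \item[(ii)] There is an even ground state for all large $a$.
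\end{enumerate}
\end{theoremalph}

Thus step~(II) is not needed to reach RH, and RH follows from the absence of level crossings at the bottom of the spectrum.

To prove Theorem~\ref{thm:A} we attach to each $a$ a function $R_a(u)$, holomorphic for $\Re u>0$, which is a quadrature approximation of
\begin{equation}\label{eq:R}
 R(u):=\sum_{\gamma\in Z}\frac1{u+\gamma^2}.
\end{equation}
Under RH, $R(u)$ is the trace of $(u+\sD^2)^{-1}$. The parity of the ground state turns out to determine the direction in which $R_a$ moves. Recall that a function $\Psi$ on $(0,\infty)$ is \emph{completely monotone} if $(-1)^m\Psi^{(m)}\geq0$ for all $m\geq0$.

\begin{propositionalph}[see Proposition~\ref{prop:monotone}]
Let $\eta=\pm1$ and $1\leq a_0<a_1$. If $\eps=\eps^\eta$ on $[a_0,a_1]$, then $\eta(R_{a_0}-R_{a_1})$ is completely monotone, and
\begin{equation*}
 \eta\big(R_{a_0}(s^2)-R_{a_1}(s^2)\big)\geq\frac{e^{-2a_1s}}{2s}\big(\eps(a_0)-\eps(a_1)\big)\qquad\text{for all }s>0.
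\end{equation*}
\end{propositionalph}

This positivity allows us to argue as in Landau's oscillation theorem. We find that $|\eps(a)|$ grows more slowly than any exponential, which gives RH.

\subsection{The converse direction}
It is then natural to ask whether (I) and (II) should be true at all. We show that they follow from a standard strengthening of RH:
\begin{itemize}
 \item[(H)] RH holds, and there are $c,A>0$ such that $|\zeta'(\rho)|\geq c|\rho|^{-A}$ at every non-trivial zero $\rho$.
\end{itemize}
For instance, (H) is a consequence of the weak Mertens conjecture (see~\cite[\S14.29]{Ti}). Let $\Phi$ be the Schwartz function such that $\hat\Phi=\Xi$, and let $\|\cdot\|$ be the $L^2$-norm.

\begin{theoremalph}[see Proposition~\ref{prop:concentration}, Proposition~\ref{prop:simple} and Theorem~\ref{thm:convergence}]\label{thm:C}
Assume (H). For all large $a$ the eigenvalue $\eps(a)$ is simple, its ground state $f_a$ is even, and there is a constant $C$ such that
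\begin{equation}\label{eq:two-sided}
 \lambda^{-C}e^{-4\pi\lambda^2}\leq\eps(a)\leq\lambda^{C}e^{-4\pi\lambda^2}.
\end{equation}
We may choose $f_a$ so that $\hat f_a(0)>0$. Then $f_a\to\Phi/\|\Phi\|$ in $L^2(\R)$, and $\hat f_a\to\Xi/\|\Phi\|$ locally uniformly on $\C$.
\end{theoremalph}

The next result accounts for the observed accuracy of the approximate zeros. Set
\begin{equation*}
 U(v):=\sqrt{1-v^2}-v\arccos v,\qquad0\leq v\leq1.
\end{equation*}
This function decreases strictly from $U(0)=1$ to $U(1)=0$.

\begin{theoremalph}[see Theorem~\ref{thm:matching} and Proposition~\ref{prop:error}]\label{thm:D}
Assume (H). There is $C>0$ such that, for every $\delta>0$ and all $a$ large enough,
\begin{equation}\label{eq:matching-intro}
 |z_j(a)-\gamma_j|\leq\lambda^C\exp\Big(-4\pi\lambda^2\,U\Big(\frac{\gamma_j}{4\pi\lambda^2}\Big)\Big)\qquad\text{whenever }\gamma_j\leq(1-\delta)4\pi\lambda^2.
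\end{equation}
Moreover, for each fixed $j$,
\begin{equation}\label{eq:error}
 \lim_{a\to\infty}\frac{z_j(a)-\gamma_j}{\eps(a)}=\frac1{2\pi\,\Xi'(\gamma_j)^2}\int_\R\frac{\Xi(t)^2}{\gamma_j-t}\,dt.
\end{equation}
\end{theoremalph}

In particular, the approximate spectrum has no spurious points below $(1-\delta)4\pi\lambda^2$, and it follows the Riemann--von Mangoldt law in that range. For $\lambda^2=13$ the exponential factor in~(\ref{eq:matching-intro}) is about $3\cdot10^{-62}$ for $j=1$ and $10^{-3}$ for $j=50$.

Hypothesis (H) says in a quantitative way that the zeros are simple. Simplicity itself cannot be dispensed with.

\begin{propositionalph}[see Proposition~\ref{prop:simple-zeros}]
Suppose that $\eps(a)$ is simple for all large $a$, and that there are ground states $f_a$ such that $\hat f_a$ converges to a non-zero multiple of $\Xi$, locally uniformly on a complex neighborhood of $\R$. Then RH holds and all the zeros of $\Xi$ are simple.
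\end{propositionalph}

With (I) understood for all large $a$, we therefore have
\begin{equation*}
 \text{(H)}\ \Longrightarrow\ \text{(I) and (II)}\ \Longrightarrow\ \text{RH with simple zeros},\qquad\qquad\text{(I)}\ \Longrightarrow\ \text{RH}.
\end{equation*}
We do not prove (I) unconditionally, and we do not know whether RH alone implies it.

The closest earlier work in the converse direction is the following. Andrews--Connes--La Gatta~\cite{ACL} obtain the simplicity, evenness and $L^2$-convergence of the ground state, with rates, from the positivity of $Q$ and an additional hypothesis (their Hypothesis~3.4). Our argument does not use that hypothesis. Assuming RH, Suzuki~\cite{Su2} proves spectral convergence for a different family of operators, which are selfadjoint extensions of differentiation on the Hilbert spaces defined by $Q$. The scale $e^{-4\pi\lambda^2}$ was predicted from prolate functions (see~\cite{CC} and~\cite[\S6.4]{Co26}). The upper bound in~(\ref{eq:two-sided}) is known unconditionally in a sharper form~\cite{EW}, so our contribution there is the lower bound. The ratio in~(\ref{eq:error}) was tabulated for $j=1$ by Groskin~\cite{Gr}.

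\subsection{Convergence in weak Lorentz ideals}
Let $h$ be a continuous positive function which is regularly varying of index $-1$, in the sense of~\cite{PT1}. The weak Lorentz ideal $\sL_h$ has quasi-norm $\|T\|_h=\sup_j\mu_j(T)/h(j)$. We realize $\sD$ as the diagonal operator on $\ell^2(\Z\setminus\{0\})$ with entry $\pm\gamma_j$ at $\pm j$. Let $\sD_a$ be the diagonal operator with entries $\pm z_j(a)$.

\begin{corollaryalph}[see \S\ref{sec:lorentz}]\label{cor:F}
Assume (H). For large $a$ the operators $\sD_a^{-1}$ belong to $\sL_{1,\infty}$ and form a bounded family in $\sL_g$. They converge to $\sD^{-1}$ in $\sL_h$ if and only if $g=\oo(h)$.
\end{corollaryalph}

Thus the ideal used in~\cite{PT1} is exactly the threshold for the convergence of the approximation.

\subsection{Organization of the paper}
Section~\ref{sec:weil} contains the basic properties of the Weil form and the construction of quadrature measures. Theorem~\ref{thm:A} is proved in Section~\ref{sec:parity}. These two sections are unconditional. Section~\ref{sec:estimates} gives estimates for ground states under (H), and Section~\ref{sec:convergence} deduces the remaining results. The facts about Bessel functions that we need are in Appendix~\ref{app:bessel}.

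\section{The Weil Quadratic Form and Quadrature Measures}\label{sec:weil}
This section sets up the notation and the tools used in the rest of the paper. We always assume $a\geq1$. The letter $C$ stands for positive constants that may change from line to line.

\subsection{The explicit formula}
The set $Z$ is invariant under $\gamma\mapsto-\gamma$ and $\gamma\mapsto\bar\gamma$. Its elements satisfy $|\Im\gamma|<\frac12$ and $|\Re\gamma|>14$, and $\OO(\log(2+|t|))$ of them have real part in $[t,t+1]$. By Stirling's formula,
\begin{equation}\label{eq:Xi-decay}
 |\Xi(z)|+|\Xi'(z)|\leq C(1+|z|)^Ce^{-\pi|\Re z|/4}\qquad\text{for }|\Im z|\leq2.
\end{equation}
We refer to~\cite{Ti} for these facts. For $\varphi\in C_c^\infty(\R)$ put $W(\varphi)=\sum_{\gamma\in Z}\hat\varphi(\gamma)$. The explicit formula reads
\begin{equation}\label{eq:explicit}
 W(\varphi)=\frac1{2\pi}\int\hat\varphi(t)\omega(t)dt+2\int\varphi(x)\cosh\frac x2\,dx-\sum_{n\geq2}\frac{\Lambda(n)}{\sqrt n}\big(\varphi(\log n)+\varphi(-\log n)\big),
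\end{equation}
where $\omega(t)=\Re\frac{\Gamma'}{\Gamma}(\frac14+\frac{it}2)-\log\pi=\log(2+|t|)+\OO(1)$.

Let $\sH_a$ be the space of functions $f\in L^2(\R)$ that vanish outside $[-a,a]$ and satisfy
\begin{equation*}
 \|f\|_{\log}^2:=\frac1{2\pi}\int\log(2+|t|)\,|\hat f(t)|^2dt<\infty.
\end{equation*}
For $f_1,f_2\in\sH_a$ we define $Q(f_1,f_2)$ as the right-hand side of~(\ref{eq:explicit}) with $\varphi=f_1*\tilde f_2$, where $\tilde f(x)=\overline{f(-x)}$. Then $Q(f)=Q(f,f)$ depends only on the restriction of $|\hat f|$ to $\R$. It is invariant under reflection and complex conjugation. Chebyshev's bound $\sum_{n\leq\lambda^2}\Lambda(n)n^{-1/2}=\OO(\lambda)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:apriori}
 \big|Q(f)-\|f\|_{\log}^2\big|\leq Ce^a\|f\|^2,\qquad f\in\sH_a.
\end{equation}

The form $Q$ is closed on $\sH_a$, the inclusion $\sH_a\subseteq L^2(\R)$ is compact, and $C_c^\infty(-a,a)$ is a form core (see~\cite[\S2]{CC}, \cite[Theorem~3.6]{CCM} and~\cite[Theorem~1.1]{Su1}). Let $V_a$ be the finite-dimensional eigenspace of $\eps(a)$. Every $f\in V_a$ satisfies
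\begin{equation}\label{eq:EL}
 Q(f,f_1)=\eps(a)\langle f,f_1\rangle\qquad\text{for all }f_1\in\sH_a.
\end{equation}
If RH holds, then approximation by elements of the core shows that
\begin{equation}\label{eq:Q-RH}
 Q(f_1,f_2)=\sum_{\gamma\in Z}\hat f_1(\gamma)\overline{\hat f_2(\gamma)}\qquad\text{for all }f_1,f_2\in\sH_a.
\end{equation}

\begin{lemma}[compare~\cite{Bo} and {\cite[Theorem~1.3]{Su1}}]\label{lem:continuity}
The functions $\eps^\pm$ are continuous and non-increasing, and $|\eps(a)|\leq Ce^a$. If $a_n\to a$ and $f_n$ is a ground state at $a_n$, then a subsequence of $(f_n)$ converges in $L^2(\R)$ to a ground state at $a$.
\end{lemma}
\begin{proof}
Monotonicity is clear, and the bound then follows from~(\ref{eq:apriori}). Let $a_n\to a$ and $\eta=\pm1$. Since $C_c^\infty(-a,a)$ is a core, $\limsup\eps^\eta(a_n)\leq\eps^\eta(a)$. Unit minimizers $f_n$ for $\eps^\eta(a_n)$ are bounded in $\sH_{a+1}$ by~(\ref{eq:apriori}). Thus every subsequence has a further subsequence converging in $L^2$ to a unit vector $f\in\sH_a$ of parity $\eta$. Along it, lower semicontinuity gives $\eps^\eta(a)\leq Q(f)\leq\liminf\eps^\eta(a_n)$. This proves continuity. The same argument without the parity constraint gives the last assertion.
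\end{proof}

\subsection{Zeros of ground states}
We shall often move or remove zeros of Fourier transforms.

\begin{lemma}\label{lem:division}
Let $f\in\sH_a$ and $\hat f(w)=0$. Then $\hat f(z)/(z-w)=\hat f_1(z)$ for some $f_1\in\sH_a$. If $w$ is real, then $\|f_1\|\leq2a\|f\|$.
\end{lemma}
\begin{proof}
Take $f_1(x)=-ie^{-iwx}\int_{-a}^xe^{iwy}f(y)dy$. This function lies in $H^1(\R)$, vanishes outside $[-a,a]$, and satisfies $f_1'+iwf_1=-if$.
\end{proof}

\begin{definition}
For $\eta=\pm1$, we denote by $\sG_a^\eta$ the set of real-valued ground states $f$ such that $f(-x)=\eta f(x)$ and all the zeros of $\hat f$ are real.
\end{definition}

For simple even ground states the next lemma is the theorem of Connes--van Suijlekom~\cite{CvS}. We use the reflection of zeros, a classical argument for Toeplitz matrices.

\begin{lemma}\label{lem:real-zeros}
If $\eps(a)=\eps^\eta(a)$, then $\sG_a^\eta$ is non-empty. In particular, if $\eps(a)$ is simple, then the Fourier transform of a ground state has only real zeros.
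\end{lemma}
\begin{proof}
Let $f\in V_a$, and suppose that $\hat f(w)=0$ with $w\notin\R$. The function
\begin{equation*}
 \frac{z-\bar w}{z-w}\hat f(z)=\hat f(z)+(w-\bar w)\frac{\hat f(z)}{z-w}
\end{equation*}
is the transform of an element of $\sH_a$, and it has the same modulus as $\hat f$ on $\R$. This element therefore lies in $V_a$. Hence $\hat f/(z-w)$ is also the transform of an element of $V_a$.

Now take a non-zero real-valued $f\in V_a$ of parity $\eta$. Successive divisions produce linearly independent elements of $V_a$, so $\hat f$ has finitely many non-real zeros. They are invariant under $w\mapsto-w$ and $w\mapsto\bar w$. The monic polynomial $P$ with these zeros is thus even and real. After normalization, $\hat f/P$ is the transform of an element of $\sG_a^\eta$.
\end{proof}

\subsection{Quadrature measures}
Krein's extension theorem~\cite{Kr} states that a continuous positive-definite function on an interval $(-L,L)$ agrees there with the Fourier transform of a finite positive measure on $\R$. We need it for the distribution $W-\eps(a)\delta_0$.

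\begin{lemma}\label{lem:quadrature}
For each $a$ there is an even positive measure $\sigma_a$ on $\R$ with the following properties.
\begin{enumerate}
 \item[(i)] $\sigma_a([t-1,t+1])\leq C\big(e^a+\log(2+|t|)\big)$, where $C$ is independent of $a$ and $t$.
 \item[(ii)] The signed measure $\tau_a:=\sigma_a+\frac{\eps(a)}{2\pi}dt$ satisfies $\int\hat\varphi\,d\tau_a=W(\varphi)$ for all $\varphi\in C_c^\infty(-2a,2a)$.
 \item[(iii)] $\int\hat f_1\overline{\hat f_2}\,d\sigma_a=Q(f_1,f_2)-\eps(a)\langle f_1,f_2\rangle$ for all $f_1,f_2\in\sH_a$.
\end{enumerate}
In particular, if $f\in V_a$, then $\hat f$ vanishes on the support of $\sigma_a$.
\end{lemma}
\begin{proof}
Let $\rho_n\geq0$ be an even mollifier supported in $(-\frac1n,\frac1n)$, with $n\geq2$. The smooth even function $(W-\eps(a)\delta_0)*\rho_n*\rho_n$ is positive-definite on $(-2a+\frac2n,2a-\frac2n)$. By Krein's theorem it is represented there by a finite positive measure $m_n$, which we may symmetrize.

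Fix $\psi\in C_c^\infty(-\frac12,\frac12)$ with $|\hat\psi|\geq1$ on $[-1,1]$, and put $\psi_t(x)=e^{-itx}\psi(x)$. By~(\ref{eq:apriori}),
\begin{equation*}
 m_n([t-1,t+1])\leq\int|\hat\psi_t|^2dm_n=Q(\psi_t*\rho_n)-\eps(a)\|\psi_t*\rho_n\|^2\leq C\big(e^a+\log(2+|t|)\big).
\end{equation*}
Hence a subsequence of $(m_n)$ converges, vaguely and against Schwartz functions, to a measure $\sigma_a$ that satisfies (i) and (ii). Property (iii) follows from (ii) for $f_1,f_2\in C_c^\infty(-a,a)$. It extends to $\sH_a$, because the transforms of a sequence converging in $\sH_a$ converge pointwise and are Cauchy in $L^2(\sigma_a)$.
\end{proof}

We fix one such measure for each $a$. No uniqueness will be needed.

\section{Parity of the Ground State and the Riemann Hypothesis}\label{sec:parity}
Our goal in this section is Theorem~\ref{thm:A}. We do not assume RH.

\subsection{Approximate resolvent traces}
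For $\Re u>0$ define
\begin{equation*}
 R_a(u):=\int\frac{d\tau_a(t)}{u+t^2}.
\end{equation*}
This is a holomorphic function by Lemma~\ref{lem:quadrature}(i). The function $R$ in~(\ref{eq:R}) is holomorphic on the same half-plane, since $\Re(\gamma^2)\geq\frac12|\gamma|^2$ for all $\gamma\in Z$. Both functions are real on $(0,\infty)$.

We write $u=s^2$ with $\Re s>0$, and we set $e_s(x)=e^{-s|x|}/(2s)$. Then $\hat e_s(z)=(u+z^2)^{-1}$ for $|\Im z|<\Re s$. Let $\chi_a\in C_c^\infty(-2a,2a)$ be even and equal to $1$ on $[-2a+1,2a-1]$, with derivatives bounded independently of $a$. The transform of $\chi_ae_s$ is $\OO((1+|z|)^{-2})$ on $|\Im z|\leq\frac12$. By mollification and dominated convergence, Lemma~\ref{lem:quadrature}(ii) therefore gives
\begin{equation}\label{eq:core-part}
 \int\widehat{\chi_ae_s}\,d\tau_b=\sum_{\gamma\in Z}\widehat{\chi_ae_s}(\gamma)\qquad\text{for all }b\geq a.
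\end{equation}

\begin{lemma}\label{lem:R-limit}
As $a\to\infty$, we have $R_a(u)\to R(u)$ uniformly on the disk $|u-4|\leq1$.
\end{lemma}
\begin{proof}
On this disk $\Re s\geq1$. Put $\psi=(1-\chi_a)e_s$. Two integrations by parts give
\begin{equation*}
 |\hat\psi(z)|\leq Ce^{-2a(1-|\Im z|)}(1+|z|)^{-2},\qquad|\Im z|\leq\tfrac12.
\end{equation*}
By~(\ref{eq:core-part}) we have $R_a(u)-R(u)=\int\hat\psi\,d\tau_a-\sum_\gamma\hat\psi(\gamma)$. Both terms are $\OO(e^{-a})$, by Lemma~\ref{lem:continuity} and Lemma~\ref{lem:quadrature}(i).
\end{proof}

\subsection{A variation formula}
The next identity compares two nearby intervals. It plays the role of Hadamard's variation formula, but requires neither differentiability in $a$ nor boundary regularity of ground states.

\begin{lemma}\label{lem:variation}
Let $|b-a|\leq1$, $f\in\sG_a^\eta$ and $f_1\in\sG_b^\eta$. Then
\begin{equation*}
 \hat f(is)\hat f_1(is)\big(R_b(u)-R_a(u)\big)=\frac{\eps(b)-\eps(a)}{2\pi}\int\frac{\hat f(t)\hat f_1(t)}{u+t^2}dt+\OO\big((b-a)^2\big).
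\end{equation*}
The remainder is uniform for $a,b$ in a bounded set and $u=s^2$ in a compact subset of $\{\Re u>0\}$.
\end{lemma}
\begin{proof}
By symmetry we may assume that $\beta:=b-a\geq0$. Put $\Delta=\eps(b)-\eps(a)$, and consider the even tempered distribution
\begin{equation*}
 T(\varphi):=\int\hat\varphi\,d(\tau_b-\tau_a).
\end{equation*}
It vanishes on $(-2a,2a)$ by Lemma~\ref{lem:quadrature}(ii). Hence it is the sum of a tempered distribution $T_+$ supported in $[2a,\infty)$ and of the reflection of $T_+$. By~(\ref{eq:core-part}),
\begin{equation}\label{eq:R-laplace}
 R_b(u)-R_a(u)=T\big((1-\chi_a)e_s\big)=s^{-1}T_+(e^{-sx}).
\end{equation}

Let $k=f*f_1$. This is a continuous function supported in $[-a-b,a+b]$. It is even, because $f$ and $f_1$ have the same parity. Its transform $\hat f\hat f_1$ vanishes on the supports of both $\sigma_a$ and $\sigma_b$. Thus, for every test function $\varphi$,
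\begin{equation*}
 (T*k)(\varphi)=\int\hat k\hat\varphi\,d(\tau_b-\tau_a)=\frac\Delta{2\pi}\int\hat k\hat\varphi\,dt=\Delta\int k\varphi\,dx.
\end{equation*}
It follows that the distribution $n:=T_+*k$ satisfies
\begin{equation}\label{eq:n}
 \operatorname{supp}n\subseteq[-\beta,\infty),\qquad n(x)+n(-x)=\Delta\,k(x).
\end{equation}
In particular, $n=\Delta\,k$ on $(\beta,\infty)$.

We claim that $n$ is continuous and uniformly bounded on $(-\infty,2)$. Fix $\chi\in C_c^\infty(0,\infty)$ such that $\chi=1$ on $[1,2b+3]$ for all the values of $b$ under consideration. On $(-\infty,2)$ we have $n=(\chi T)*k$. By Lemma~\ref{lem:quadrature}(i),
\begin{equation*}
 \widehat{\chi T}(t)=\int\hat\chi(t+t')\,d(\tau_b-\tau_a)(t')=\OO\big(\log(2+|t|)\big).
\end{equation*}
Hence the transform of $(\chi T)*k$ has $L^1$-norm at most $C\|f\|_{\log}\|f_1\|_{\log}$. This is uniformly bounded by~(\ref{eq:apriori}), which proves the claim.

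Thus $n$ is a continuous function with compact support. Taking Laplace transforms and using~(\ref{eq:n}), we obtain
\begin{equation*}
 T_+(e^{-sx})\,\hat k(is)=\int n(x)e^{-sx}dx=\Delta\int_0^\infty k(x)e^{-sx}dx+2\int_0^\beta n(-x)\sinh(sx)\,dx.
\end{equation*}
The last term is $\OO(\beta^2)$. Moreover, as $k$ is even,
\begin{equation*}
 s^{-1}\int_0^\infty k(x)e^{-sx}dx=\int k\,e_s\,dx=\frac1{2\pi}\int\frac{\hat k(t)}{u+t^2}dt.
\end{equation*}
Together with~(\ref{eq:R-laplace}) this gives the result.
\end{proof}

For $f\in\sG_a^\eta$ we have $\hat f^2=\eta|\hat f|^2$ on $\R$. This leads us to define
\begin{equation*}
 \Psi_f(u):=\frac1{2\pi\hat f(is)^2}\int\frac{|\hat f(t)|^2}{u+t^2}dt,\qquad u=s^2.
\end{equation*}
Since $\hat f$ has only real zeros, $\Psi_f$ is holomorphic for $\Re u>0$.

\begin{lemma}\label{lem:CM}
If $f\in\sG_a^\eta$, then $\Psi_f$ is completely monotone, and $\Psi_f(s^2)\geq e^{-2as}/(2s)$ for all $s>0$.
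\end{lemma}
\begin{proof}
The function $\hat f$ is of exponential type, is even or odd, and has only real zeros. Let $z_j$ be its positive zeros. Hadamard's factorization theorem gives
\begin{equation*}
 \hat f(is)=c\,s^m\prod_j\big(1+s^2/z_j^2\big).
\end{equation*}
The constant $c$ is real, since $\hat f(is)=\int f(x)e^{-sx}dx$ is real for real $s$. Therefore,
\begin{equation*}
 \Psi_f(u)=\frac1{2\pi c^2}\,u^{-m}\prod_j\big(1+u/z_j^2\big)^{-2}\int\frac{|\hat f(t)|^2}{u+t^2}dt.
\end{equation*}
Each factor is completely monotone. This property passes to finite products by Leibniz's rule, and then to the infinite product by locally uniform convergence on $\{\Re u>0\}$.

Since $f$ vanishes on $(-\infty,-a)$, we have
\begin{equation*}
 e^{-as}\hat f(is)=\frac1\pi\int\frac s{s^2+t^2}\,e^{iat}\hat f(t)\,dt,\qquad s>0.
\end{equation*}
The Poisson kernel has total mass $1$. The Cauchy--Schwarz inequality thus gives $e^{-2as}\hat f(is)^2\leq\frac s\pi\int|\hat f(t)|^2(s^2+t^2)^{-1}dt$, which is the lower bound.
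\end{proof}

\begin{proposition}\label{prop:monotone}
Suppose that $\eps=\eps^\eta$ on $[a_0,a_1]$. Then $\eta(R_{a_0}-R_{a_1})$ is completely monotone, and
\begin{equation}\label{eq:monotone}
 \eta\big(R_{a_0}(s^2)-R_{a_1}(s^2)\big)\geq\frac{e^{-2a_1s}}{2s}\big(\eps(a_0)-\eps(a_1)\big)\qquad\text{for all }s>0.
\end{equation}
\end{proposition}
\begin{proof}
Fix $u=s^2>0$ and an integer $m\geq0$. Put $c_0=e^{-2a_1s}/(2s)$, and $c_m=0$ for $m\geq1$. It is enough to show that
\begin{equation*}
 y(a):=-\eta(-1)^mR_a^{(m)}(u)+c_m\eps(a)
\end{equation*}
is non-decreasing on $[a_0,a_1]$.

Let $b_n\to a$ in $[a_0,a_1]$. By Lemma~\ref{lem:real-zeros} we can pick $f_n\in\sG_{b_n}^\eta$. By Lemma~\ref{lem:continuity}, after passing to a subsequence, $f_n$ converges in $L^2$ to a ground state $f$ at $a$. Then $\hat f_n\to\hat f$ locally uniformly on $\C$, and so $f\in\sG_a^\eta$ by Hurwitz's theorem. We apply Lemma~\ref{lem:variation} to the pair $(f,f_n)$. Uniformly on a small disk centered at $u$, we get
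\begin{equation*}
 \eta(R_{b_n}-R_a)=\big(\eps(b_n)-\eps(a)\big)\big(\Psi_f+\oo(1)\big)+\OO\big((b_n-a)^2\big).
\end{equation*}
By Cauchy's formula we may differentiate this $m$ times. Hence
\begin{equation*}
 y(b_n)-y(a)=\big(\eps(a)-\eps(b_n)\big)\big(\kappa+\oo(1)\big)+\OO\big((b_n-a)^2\big),\qquad\kappa:=(-1)^m\Psi_f^{(m)}(u)-c_m.
\end{equation*}
Here $\kappa\geq0$ by Lemma~\ref{lem:CM}.

Every sequence $b_n\to a$ has a subsequence of this kind. It follows that $y$ is continuous, and that
\begin{equation*}
 \liminf_{b\downarrow a}\frac{y(b)-y(a)}{\ell(b)-\ell(a)}\geq0\quad\text{for }a_0\leq a<a_1,\qquad\text{where }\ell(a):=a-\eps(a).
\end{equation*}
The function $\ell$ is continuous and strictly increasing. Thus, for each $\theta>0$, the continuous function $y+\theta\ell$ is strictly larger immediately to the right of any point than at that point. Such a function is non-decreasing. Letting $\theta\to0$ completes the proof.
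\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}
We use the following variant of Weil's criterion, whose proof is a standard Laplace transform argument.

\begin{lemma}\label{lem:subexp}
If $|\eps(a)|=\OO(e^{\theta a})$ for every $\theta>0$, then RH holds.
\end{lemma}
\begin{proof}
Let $\varphi\in C_c^\infty(-1,1)$ be real and even, and put $\varphi_x=\varphi(\cdot-x)$. For $x\geq0$ define
\begin{equation*}
 q(x):=Q(\varphi_{x/2},\varphi_{-x/2})=\sum_{\gamma\in Z}\hat\varphi(\gamma)^2e^{i\gamma x}.
\end{equation*}
The functions $\varphi_{\pm x/2}$ lie in $\sH_a$ with $a=1+x/2$, and $Q(\varphi_{\pm x/2})=Q(\varphi)$. The Cauchy--Schwarz inequality for the non-negative form $Q-\eps(a)\|\cdot\|^2$ gives
\begin{equation*}
 |q(x)|\leq|Q(\varphi)|+2\,|\eps(1+x/2)|\,\|\varphi\|^2.
\end{equation*}
Hence $\int_0^\infty q(x)e^{-sx}dx$ is holomorphic for $\Re s>0$. For $\Re s>\frac12$ it agrees with the meromorphic function $\sum_\gamma\hat\varphi(\gamma)^2/(s-i\gamma)$, which therefore has no pole with $\Re s>0$. Given $\gamma\in Z$, we can choose $\varphi$ with $\hat\varphi(\gamma)\neq0$. Thus $\Im\gamma\geq0$ for all $\gamma\in Z$, and RH follows by symmetry.
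\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that there are $\eta=\pm1$ and $a_0$ such that $\eps=\eps^\eta$ on $[a_0,\infty)$. We show that RH holds. The functions
\begin{equation*}
 \Theta_a:=\eta(R_{a_0}-R_a)\qquad\text{and}\qquad\Theta:=\eta(R_{a_0}-R)
\end{equation*}
are holomorphic for $\Re u>0$, so their Taylor series at $u=4$ converge on $(0,4)$. By Proposition~\ref{prop:monotone}, for each $m$ the number $(-1)^m\Theta_a^{(m)}(4)$ is non-decreasing in $a\geq a_0$. By Lemma~\ref{lem:R-limit} it converges to $(-1)^m\Theta^{(m)}(4)$. Therefore, for $0<u<4$,
\begin{equation*}
 \Theta_a(u)=\sum_{m\geq0}\frac{(4-u)^m}{m!}(-1)^m\Theta_a^{(m)}(4)\leq\sum_{m\geq0}\frac{(4-u)^m}{m!}(-1)^m\Theta^{(m)}(4)=\Theta(u).
\end{equation*}
Combining this with~(\ref{eq:monotone}) gives
\begin{equation*}
 0\leq\eps(a_0)-\eps(a)\leq2s\,\Theta(s^2)\,e^{2as}\qquad\text{for all }a\geq a_0\text{ and }0<s<2.
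\end{equation*}
Lemma~\ref{lem:subexp} then yields RH.

Consequently, if RH fails, then neither $\eps^+\leq\eps^-$ nor $\eps^-\leq\eps^+$ holds on a half-line. This is the first assertion of the theorem, and it contradicts~(ii). By continuity we then have $\eps^+(a)=\eps^-(a)$ for arbitrarily large $a$. At such points $\eps(a)$ is a multiple eigenvalue, which contradicts~(i).
\end{proof}

\begin{remark}
The proof uses the hypothesis for all large real values of $a$. It does not apply if the hypothesis is only known along a sequence, for instance for integer values of $\lambda^2$.
\end{remark}

\section{Estimates for Ground States}\label{sec:estimates}
We now turn to the converse direction. In this section we assume RH, so that~(\ref{eq:Q-RH}) holds and $\eps(a)\geq0$. We set
\begin{equation*}
 X:=2\pi\lambda^2=2\pi e^{2a}.
\end{equation*}
All statements are for $a$ large enough. When a parameter $\delta\in(0,\frac12)$ is present, the threshold for $a$ may depend on $\delta$, but the constants $C$ do not. We write $I_\nu$ and $K_\nu$ for the modified Bessel functions.

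Our aim is to show that the two sides of the Rayleigh quotient of a ground state live in different places. The norm $\|f\|$ comes from frequencies below $X^{1/4}$, whereas $Q(f)$ comes from the zeros above $2(1-\delta)X$.

\subsection{Trial functions}
The following construction uses the summation map of Connes--Consani~\cite{CC}. We replace their prolate functions by Kaiser--Bessel windows (see~\cite{Le}), whose transforms are explicit.

\begin{lemma}\label{lem:trial}
For $m\in\{8,9\}$ there is $k_m\in\sH_a$ such that $\|k_m\|\leq X^Ce^X$ and, for real $t$,
\begin{equation*}
 \hat k_m(t)=\Xi(t)\,I_{m+\frac14-\frac{it}2}(X)+r_m(t),\qquad|r_m(t)|\leq\frac{X^C}{1+t^2},\qquad|r_m'(t)|\leq X^C.
\end{equation*}
In particular, $Q(k_m)\leq X^C$ and $\eps(a)\leq X^Ce^{-2X}$.
\end{lemma}
\begin{proof}
Let $E_\nu(y)=\sum_{l\geq0}y^l/(l!\,\Gamma(l+\nu+1))$. Then $E_\nu'=E_{\nu+1}$ and $I_\nu(X)=(X/2)^\nu E_\nu(X^2/4)$. Define an even function of class $C^7$ by
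\begin{equation*}
 w_0(y)=(X/2)^m\big(1-y^2/\lambda^2\big)^mE_m\big(\pi^2\lambda^2(\lambda^2-y^2)\big)\quad\text{for }|y|\leq\lambda,
\end{equation*}
and $w_0(y)=0$ otherwise. Integrating the series term by term gives
\begin{equation}\label{eq:mellin}
 \int_0^\infty w_0(y)y^{s-1}dy=\tfrac12\pi^{-s/2}\Gamma(s/2)\,I_{m+s/2}(X),\qquad\Re s>0.
\end{equation}
Let $\sF$ be the Fourier transform with kernel $e^{-2\pi ixy}$. We expand the kernel in powers of $y$, apply~(\ref{eq:mellin}) at odd integers, and sum the resulting Taylor series. This yields
\begin{equation*}
 \sF w_0(y)=(X/2)^{m+\frac12}E_{m+\frac12}\big(\pi^2\lambda^2(\lambda^2-y^2)\big).
\end{equation*}

For fixed $\nu\geq0$ we have $|E_\nu(v)|\leq C(1+|v|)^{-\nu/2}$ on $(-\infty,20]$, because $E_\nu(-v)=v^{-\nu/2}J_\nu(2\sqrt v)$ for $v>0$. If $\log y\geq a-\lambda^{-4}$, then $v=\pi^2\lambda^2(\lambda^2-y^2)$ satisfies $v\leq20$ and $1+|v|\geq y^2/(2\lambda^2)$. With $D=y\,\frac d{dy}$ we deduce that
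\begin{equation}\label{eq:tail}
 |D^l\sF w_0(y)|\leq X^Cy^{-4}\qquad\text{for }\log y\geq a-\lambda^{-4}\text{ and }0\leq l\leq4.
\end{equation}

Put $w=D(D+1)w_0$. Then $\sF w=D(D+1)\sF w_0$, and $w(0)=\sF w(0)=0$. By Poisson's summation formula,
\begin{equation*}
 k(x):=e^{-x/2}\sum_{n\geq1}w(ne^{-x})=e^{x/2}\sum_{n\geq1}\sF w(ne^x).
\end{equation*}
The first sum shows that $k$ is of class $C^2$, vanishes for $x\leq-a$, and is bounded by $X^Ce^X$ on $[-a,a]$. The second sum and~(\ref{eq:tail}) show that $k$, $k'$ and $k''$ are bounded by $X^Ce^{-3x}$ for $x\geq a-\lambda^{-4}$. For $s=\frac12-iz$ with $\Re s>1$, the first sum and~(\ref{eq:mellin}) give
\begin{equation*}
 \hat k(z)=\zeta(s)\,s(s-1)\int_0^\infty w_0(y)y^{s-1}dy=\Xi(z)\,I_{m+s/2}(X).
\end{equation*}
By analytic continuation this also holds for real $z$.

Let $\chi$ be smooth, equal to $1$ for $x\leq a-\lambda^{-4}$ and to $0$ for $x\geq a$, with $\chi^{(l)}=\OO(\lambda^{4l})$. Set $k_m=\chi k$. Then $r_m$ is the transform of $(\chi-1)k$, and the stated bounds follow by integration by parts.

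Finally, $\hat k_m=r_m$ on $Z$, and so $Q(k_m)\leq X^C$. As $I_{m+1/4}(X)\sim(2\pi X)^{-1/2}e^X$, we have $\|k_m\|\geq(2a)^{-1/2}|\hat k_m(0)|\geq X^{-1}e^X$. This gives the bound for $\eps(a)$.
\end{proof}

For the rest of this section we assume (H). By Stirling's formula it gives
\begin{equation}\label{eq:Xi-prime}
 |\Xi'(\gamma)|\geq C^{-1}|\gamma|^{1-A}e^{-\pi|\gamma|/4},\qquad\gamma\in Z.
\end{equation}
Since $\zeta''(\frac12+it)=\OO(1+|t|)$, Taylor's formula also shows that the distance from $\gamma$ to any other zero is at least $C^{-1}|\gamma|^{-A-1}$. Thus
\begin{equation}\label{eq:gap}
 |\gamma-\gamma'|\geq4d\quad\text{for }\gamma\neq\gamma'\text{ in }Z\text{ with }|\gamma|\leq3X,\qquad\text{where }d:=X^{-A-2}.
\end{equation}

\begin{lemma}\label{lem:lagrange}
For each $\gamma\in Z$ with $|\gamma|\leq2(1-\delta)X$ there are $p,q\in\sH_a$ such that $\hat p(z)=(z-\gamma)\hat q(z)$ and
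\begin{gather}
 |\hat q(\gamma)|\geq X^{-C}e^{XU(|\gamma|/2X)},\label{eq:q-large}\\
 Q(p)+\sum_{\gamma'\neq\gamma}|\hat q(\gamma')|^2+\eps(a)\big(\|p\|^2+\|q\|^2\big)\leq X^C.\label{eq:q-small}
\end{gather}
\end{lemma}
\begin{proof}
Put $v=|\gamma|/2X$ and $\nu=8+\frac14-\frac{i\gamma}2$. We apply~(\ref{eq:K-shift}) with $\alpha=\arcsin v$. As $X\cos\alpha\geq1$ for large $a$, this gives
\begin{equation*}
 |K_\nu(X)|+|K_{\nu+1}(X)|\leq Ce^{-X(v\alpha+\cos\alpha)}=Ce^{-\pi|\gamma|/4-XU(v)}.
\end{equation*}
By the Wronskian identity~(\ref{eq:wronskian}), one of $|I_\nu(X)|$ and $|I_{\nu+1}(X)|$ is then at least $X^{-C}e^{\pi|\gamma|/4+XU(v)}$. In view of~(\ref{eq:Xi-prime}) and Lemma~\ref{lem:trial}, there is $m\in\{8,9\}$ such that $|\hat k_m'(\gamma)|\geq X^{-C}e^{XU(v)}$. Here we use that $U(v)\geq U(1-\delta)>0$, so that terms of size $X^C$ are negligible.

Fix $\varphi\in C_c^\infty(-1,1)$ with $\hat\varphi(0)=1$, and define $p$ by
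\begin{equation*}
 \hat p(z)=\hat k_m(z)-r_m(\gamma)\hat\varphi(z-\gamma).
\end{equation*}
Then $\hat p(\gamma)=0$, $Q(p)\leq X^C$ and $\|p\|\leq X^Ce^X$. Lemma~\ref{lem:division} provides $q$, with $\|q\|\leq2a\|p\|$. Since $\hat q(\gamma)=\hat p'(\gamma)$, we get~(\ref{eq:q-large}). By~(\ref{eq:gap}) the sum in~(\ref{eq:q-small}) is at most $d^{-2}Q(p)$. The last term in~(\ref{eq:q-small}) is controlled by the bound $\eps(a)\leq X^Ce^{-2X}$.
\end{proof}

\subsection{A sampling inequality}
We recover $\hat f$ from its values on $Z$ by Lagrange interpolation. The weight is a Bessel function $K_{iz/2}$, of the kind that P\'olya~\cite{Po} used as a model for $\Xi$.

\begin{proposition}\label{prop:sampling}
For all $f\in\sH_a$ and $t\in\R$,
\begin{equation*}
 |\hat f(t)|\leq(X+|t|)^C\big(e^{6X/7}+e^{X-|t|/6}\big)\,Q(f)^{1/2}.
\end{equation*}
\end{proposition}
\begin{proof}
By continuity we may assume that $t\notin Z$. Fix an integer $N\geq A+A_0+3$, where $A_0$ is as in Lemma~\ref{lem:contour}. Set
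\begin{equation*}
 S(z)=\Big(\frac{\sin(z/X)}{z/X}\Big)^N,\qquad Y=Xe^{2N/X}=X+\OO(1).
\end{equation*}
For $j\in\{0,1\}$ consider the meromorphic function
\begin{equation*}
 M(z)=\hat f(z)\,S(z-t)\,K_{j+iz/2}(Y)/\Xi(z).
\end{equation*}
We have $(Y/2\pi)^{1/2}=e^{a+N/X}$. Thus the exponential factor in Lemma~\ref{lem:contour} cancels the exponential growth of $\hat f(z)S(z-t)$. It follows that, for fixed $a$, $f$ and $t$, we have $M=\OO(n^{A_0-N})$ on the contours $\Gamma_n$ of that lemma. We integrate $M(z)/(z-t)$ over $\Gamma_n$ and let $n\to\infty$. As the zeros of $\Xi$ are simple, we obtain
\begin{equation*}
 \hat f(t)K_{j+it/2}(Y)=\sum_{\gamma\in Z}\hat f(\gamma)\,S(\gamma-t)\,\frac{K_{j+i\gamma/2}(Y)}{\Xi'(\gamma)}\cdot\frac{\Xi(t)}{t-\gamma}.
\end{equation*}

In this sum $|\hat f(\gamma)|\leq Q(f)^{1/2}$. The first quotient is $\OO(|\gamma|^A)$ by~(\ref{eq:Xi-prime}) and Lemma~\ref{lem:bessel}. The second one is $\OO((1+|t|)^Ce^{-\pi|t|/4})$ uniformly in $\gamma$, by~(\ref{eq:Xi-decay}) and the mean value theorem. In addition, $\sum_\gamma|\gamma|^A|S(\gamma-t)|\leq(X+|t|)^C$. Hence
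\begin{equation*}
 |\hat f(t)K_{j+it/2}(Y)|\leq(X+|t|)^Ce^{-\pi|t|/4}Q(f)^{1/2},\qquad j=0,1.
\end{equation*}
We multiply by $Y|I_{1-j+it/2}(Y)|$ and add the two inequalities. By~(\ref{eq:wronskian}) the left-hand side is then at least $|\hat f(t)|$. The bound for $I$ in Lemma~\ref{lem:bessel} gives the result.
\end{proof}

\subsection{Concentration of ground states}

\begin{proposition}\label{prop:concentration}
We have $X^{-C}e^{-2X}\leq\eps(a)\leq X^Ce^{-2X}$. Moreover, uniformly over all ground states $f$,
\begin{gather}
 \frac1{2\pi}\int_{|t|\leq X^{1/4}}|\hat f(t)|^2dt=1-\oo(1),\label{eq:mass}\\
 \sum_{|\gamma|\leq2(1-\delta)X}|\hat f(\gamma)|^2\leq e^{-XU(1-\delta)}\,\eps(a).\label{eq:energy}
\end{gather}
\end{proposition}
\begin{proof}
The upper bound for $\eps(a)$ is in Lemma~\ref{lem:trial}. Together with Proposition~\ref{prop:sampling} it gives
\begin{equation*}
 |\hat f(t)|\leq(X+|t|)^C\big(e^{-X/7}+e^{-|t|/6}\big).
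\end{equation*}
Hence the range $X^{1/4}\leq|t|\leq\exp(X^{3/4})$ contributes $\oo(1)$ to $\int|\hat f|^2$. By~(\ref{eq:apriori}) we have $\|f\|_{\log}^2=\OO(X^{1/2})$, and so the range $|t|\geq\exp(X^{3/4})$ contributes $\OO(X^{-1/4})$. This proves~(\ref{eq:mass}). Inserting Proposition~\ref{prop:sampling} into~(\ref{eq:mass}) gives $1\leq X^Ce^{2X}\eps(a)$, which is the lower bound.

Let $\gamma$ and $q$ be as in Lemma~\ref{lem:lagrange}. We isolate the term of $\gamma$ in the identity $Q(f,q)=\eps(a)\langle f,q\rangle$. The Cauchy--Schwarz inequality and~(\ref{eq:q-small}) give
\begin{equation*}
 |\hat f(\gamma)|\,|\hat q(\gamma)|\leq X^C\eps(a)^{1/2}.
\end{equation*}
By~(\ref{eq:q-large}) we get $|\hat f(\gamma)|^2\leq X^Ce^{-2XU(1-\delta)}\eps(a)$. Summing over the $\OO(X\log X)$ zeros in question gives~(\ref{eq:energy}).
\end{proof}

\section{Convergence of Ground States and Spectra}\label{sec:convergence}
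In this section we prove the remaining statements of the Introduction. We keep the conventions of Section~\ref{sec:estimates}, and we assume (H) except in \S\ref{sec:multiple}. The common idea is that a superfluous zero of $\hat f$ could be moved outwards, and by Proposition~\ref{prop:concentration} this would lower the Rayleigh quotient.

\subsection{Simplicity and evenness}

\begin{proposition}\label{prop:simple}
For large $a$ the eigenvalue $\eps(a)$ is simple, and its ground states are even and satisfy $\hat f(0)\neq0$.
\end{proposition}
\begin{proof}
Suppose that $f$ is a ground state with $\hat f(0)=0$. By Lemma~\ref{lem:division} there is $f_1\in\sH_a$ such that $\hat f_1(z)=X\hat f(z)/z$. We have $|\hat f_1|\leq|\hat f|$ outside $[-X,X]$, so~(\ref{eq:energy}) gives $Q(f_1)\leq(1+\oo(1))\eps(a)$. On the other hand, (\ref{eq:mass}) gives $\|f_1\|^2\geq(1-\oo(1))X^{3/2}$. As $\eps(a)>0$, this contradicts $Q(f_1)\geq\eps(a)\|f_1\|^2$.

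Thus the linear form $f\mapsto\hat f(0)$ is injective on $V_a$. It follows that $V_a$ is one-dimensional and contains no non-zero odd function. Being invariant under reflection, it consists of even functions.
\end{proof}

From now on $f_a$ is the ground state with $\hat f_a(0)>0$, and we write $F=\hat f_a$. This function is even and real on $\R$. By Lemma~\ref{lem:real-zeros} and Hadamard's theorem,
\begin{equation}\label{eq:product}
 F(z)=F(0)\prod_{j\geq1}\big(1-z^2/z_j(a)^2\big),\qquad0<z_1(a)\leq z_2(a)\leq\cdots.
\end{equation}
We have $|F(z)|\leq\sqrt{2a}\,e^{a|\Im z|}$. By~(\ref{eq:mass}) there is a real $t_0$ with $|t_0|\leq X^{1/4}$ and $|F(t_0)|\geq X^{-1/4}$. Jensen's formula centered at $t_0$ therefore gives
\begin{equation}\label{eq:jensen}
 \#\{j;\ z_j(a)\leq r\}\leq Car\qquad\text{for all }r\geq X/2.
\end{equation}

\subsection{Matching of the spectra}

\begin{theorem}\label{thm:matching}
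For large $a$ we have $|z_j(a)-\gamma_j|\leq X^Ce^{-2XU(\gamma_j/2X)}$ whenever $\gamma_j\leq2(1-\delta)X$.
\end{theorem}
\begin{proof}
Put $T_0=2(1-\delta)X$ and $T=2(1-\frac\delta2)X$. For $0<\gamma\leq T$ in $Z$ let $J_\gamma=[\gamma-d,\gamma+d]$. These intervals are disjoint by~(\ref{eq:gap}).

\smallskip
\emph{Step 1. Every zero of $F$ in $(0,T_0+1]$ lies in some $J_\gamma$, and no $J_\gamma$ contains two of them, counted with multiplicity.}

Suppose this fails. If $z_0\in(0,T_0+1]$ is a zero that lies in no $J_\gamma$, set
\begin{equation*}
 F_1(z)=F(z)\,\frac{z^2-T^2}{z^2-z_0^2}.
\end{equation*}
If $z_0$ and $z_0'$ are two zeros in $J_\gamma\cap(0,T_0+1]$, set instead
\begin{equation*}
 F_1(z)=F(z)\,\frac{z^2-T^2}{z^2-z_0^2}\cdot\frac{z^2-\gamma^2}{z^2-(z_0')^2}.
\end{equation*}
In the second case $F_1(\pm\gamma)=0$, and the last factor is $1+\OO(\sqrt d)$ at real points whose distance to $\pm\gamma$ is at least $\sqrt d$. In both cases $F_1=\hat f_1$ for some $f_1\in\sH_a$, by Lemma~\ref{lem:division}.

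For $\gamma'\in Z$ we have $|F_1(\gamma')|\leq(1+\oo(1))|F(\gamma')|$ if $|\gamma'|>T$, and $|F_1(\gamma')|\leq X^C|F(\gamma')|$ if $|\gamma'|\leq T$. Using~(\ref{eq:energy}) with $\delta/2$ in place of $\delta$, we get
\begin{equation*}
 Q(f_1)\leq(1+\oo(1))\,\eps(a).
\end{equation*}
For $|t|\leq X^{1/4}$ and large $a$, we have
\begin{equation*}
 \Big|\frac{t^2-T^2}{t^2-z_0^2}\Big|\geq\frac{T^2-X^{1/2}}{(T_0+1)^2}\geq1+\delta.
\end{equation*}
As $|F|^2\leq2a$ on $\R$, the $\sqrt d$-neighborhoods of $\pm\gamma$ contribute $\oo(1)$ to the integral in~(\ref{eq:mass}). Hence $\|f_1\|\geq1+\delta-\oo(1)$. This contradicts $Q(f_1)\geq\eps(a)\|f_1\|^2$.

\smallskip
\emph{Step 2. Each $J_\gamma$ with $\gamma\leq T_0$ contains a zero of $F$, which satisfies the stated bound.}

We argue as in the Kato--Temple inequality. Let $p$ and $q$ be as in Lemma~\ref{lem:lagrange}, and consider the positive measure $d\sigma=|\hat q|^2d\sigma_a$. It is supported on the zeros of $F$. By Lemma~\ref{lem:quadrature}(iii), (\ref{eq:q-small}), and the equality $\hat p(\gamma)=0$, we have
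\begin{align*}
 \sigma(\R)&=Q(q)-\eps(a)\|q\|^2\geq|\hat q(\gamma)|^2-X^C,\\
 \Big|\int(t-\gamma)\,d\sigma(t)\Big|&=\big|Q(p,q)-\eps(a)\langle p,q\rangle\big|\leq X^C,\\
 \int(t-\gamma)^2d\sigma(t)&=Q(p)-\eps(a)\|p\|^2\leq X^C.
\end{align*}
The third line shows that $\int_{\R\setminus J_\gamma}(1+|t-\gamma|)\,d\sigma\leq X^C$. The first line and~(\ref{eq:q-large}) then give $\sigma(J_\gamma)\geq\frac12|\hat q(\gamma)|^2>0$. Thus $J_\gamma$ contains a zero $z$ of $F$, which is unique by Step~1. The second line now gives $|z-\gamma|\,\sigma(J_\gamma)\leq X^C$. By~(\ref{eq:q-large}) this is the required bound for $|z-\gamma|$.

Together, the two steps show that for $\gamma_j\leq T_0$ the zero in $J_{\gamma_j}$ is $z_j(a)$.
\end{proof}

\subsection{Convergence to Riemann's $\Xi$-function}

\begin{theorem}\label{thm:convergence}
As $a\to\infty$, we have $\hat f_a\to\Xi/\|\Phi\|$ in $L^2(\R)$ and locally uniformly on $\C$.
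\end{theorem}
\begin{proof}
We compare~(\ref{eq:product}) with $\Xi(z)=\Xi(0)\prod_j(1-z^2/\gamma_j^2)$. Suppose that $|z|\leq X^{1/4}+1$ and $\dist(z,Z)\geq d$. By Theorem~\ref{thm:matching} with $\delta=\frac14$, the products over the indices with $\gamma_j\leq X$ have ratio $1+\OO(X^{-1})$. The remaining indices satisfy $z_j(a)\geq X-1$. By~(\ref{eq:jensen}) and the Riemann--von Mangoldt formula, the sum of $z_j(a)^{-2}+\gamma_j^{-2}$ over these indices is $\OO(X^{-1}\log X)$. Thus
\begin{equation*}
 \frac{F(z)}{F(0)}=\frac{\Xi(z)}{\Xi(0)}\big(1+\OO(X^{-1/3})\big).
\end{equation*}
Applying the maximum principle on the disks $|z-\gamma|\leq d$, we obtain
\begin{equation*}
 \Big|\frac{F(z)}{F(0)}-\frac{\Xi(z)}{\Xi(0)}\Big|\leq CX^{-1/3}\max_{|w-z|\leq1}|\Xi(w)|\qquad\text{for all }|z|\leq X^{1/4}.
\end{equation*}
The left-hand side therefore tends to $0$ locally uniformly. By~(\ref{eq:Xi-decay}) its $L^2$-norm on $[-X^{1/4},X^{1/4}]$ tends to $0$ as well. In view of~(\ref{eq:mass}), it follows that $F(0)\to\Xi(0)/\|\Phi\|$ and that $F\to\Xi/\|\Phi\|$ in both senses.
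\end{proof}

This completes the proof of Theorem~\ref{thm:C}. The next result completes that of Theorem~\ref{thm:D}.

\begin{proposition}\label{prop:error}
The formula~(\ref{eq:error}) holds for every $j\geq1$.
\end{proposition}
\begin{proof}
Let $G(z)=F(z)/(z-z_j(a))$. By~(\ref{eq:EL}) and Lemma~\ref{lem:division},
\begin{equation*}
 \big(\gamma_j-z_j(a)\big)G(\gamma_j)^2+\sum_{\gamma\neq\gamma_j}\frac{F(\gamma)^2}{\gamma-z_j(a)}=\frac{\eps(a)}{2\pi}\int F(t)G(t)dt.
\end{equation*}
The sum is $\OO(\eps(a)/X)$, as we see by splitting it at $|\gamma|=X$ and using~(\ref{eq:energy}). By Theorem~\ref{thm:convergence} and the maximum principle, $G$ converges to $\|\Phi\|^{-1}\Xi(z)/(z-\gamma_j)$ locally uniformly and in $L^2(\R)$. In particular, $G(\gamma_j)\to\Xi'(\gamma_j)/\|\Phi\|\neq0$. We divide by $\eps(a)$ and let $a\to\infty$.
\end{proof}

\subsection{Weak Lorentz ideals}\label{sec:lorentz}

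\begin{proof}[Proof of Corollary~\ref{cor:F}]
By~(\ref{eq:jensen}), for fixed $a$ we have $z_j(a)^{-1}=\OO(j^{-1})$, that is, $\sD_a^{-1}\in\sL_{1,\infty}$. Using Theorem~\ref{thm:matching} for $r\leq X$ and~(\ref{eq:jensen}) for $r\geq X$, we get
\begin{equation*}
 \#\{j;\ z_j(a)\leq r\}\leq Cr\log(2+r)\qquad\text{for all }r>0,
\end{equation*}
with $C$ independent of $a$. Hence $z_j(a)^{-1}\leq Cg(j)$, which is the boundedness in $\sL_g$.

Set $B_a=\sD_a^{-1}-\sD^{-1}$. Its diagonal entries at $\pm j$ are $\OO(g(j))$ uniformly in $a$, and each of them tends to $0$. Thus $\mu_j(B_a)\leq\min\{Cg(j),\|B_a\|\}$, and the operator norm $\|B_a\|$ tends to $0$. If $g=\oo(h)$, this implies that $\|B_a\|_h\to0$.

Conversely, for fixed $a$ we have $\mu_j(\sD_a^{-1})=\oo(g(j))$. By~\cite[Corollary~4.17]{PT1}, adding such an operator does not change the limit of $\mu_j/g(j)$. Hence $\mu_j(B_a)\sim\pi^{-1}g(j)$ by~(\ref{eq:weyl}), and so $\|B_a\|_h\geq\pi^{-1}\limsup_jg(j)/h(j)$. Convergence in $\sL_h$ therefore forces $g=\oo(h)$.
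\end{proof}

\subsection{Simplicity of the zeta zeros}\label{sec:multiple}
Here we no longer assume (H).

\begin{proposition}\label{prop:simple-zeros}
Suppose that $\eps(a)$ is simple for all large $a$. Suppose also that there are ground states $f_a$ and $c\neq0$ such that $\hat f_a\to c\,\Xi$ locally uniformly on a complex neighborhood of $\R$. Then RH holds and all the zeros of $\Xi$ are simple.
\end{proposition}
\begin{proof}
RH holds by Theorem~\ref{thm:A}, and so $\eps(a)\to0$ by Lemma~\ref{lem:trial}. Under RH a positive proportion of the zeros are simple~\cite{Mo}, while a non-zero function of exponential type has only $\OO(r)$ zeros in $[-r,r]$. Hence $\hat f_a$ does not vanish identically on $Z$, and $\eps(a)>0$.

Let $\gamma$ be a zero of multiplicity $m$. The function $\Xi(t)/(t-\gamma)^m$ is a Schwartz function that vanishes at all the zeros other than $\gamma$, but not at $\gamma$. Choose $\varphi_a\in C_c^\infty(-a,a)$ such that $\hat\varphi_a$ converges to it in the Schwartz topology. From $Q(f_a,\varphi_a)=\eps(a)\langle f_a,\varphi_a\rangle$ and the Cauchy--Schwarz inequality we get $\hat f_a(\gamma)=\oo(\eps(a)^{1/2})$. As this holds for each $\gamma$, and $\sum_\gamma|\hat f_a(\gamma)|^2=\eps(a)$, it follows that
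\begin{equation}\label{eq:escape}
 \sum_{\gamma\in Z}\gamma^{-2}|\hat f_a(\gamma)|^2=\oo\big(\eps(a)\big).
\end{equation}

Now suppose that $\gamma_0$ is a multiple zero. By Hurwitz's theorem $\hat f_a$ has two zeros $w_a$ and $w_a'$, counted with multiplicity, that converge to $\gamma_0$. By Lemma~\ref{lem:division} there is $q_a\in\sH_a$ such that
\begin{equation*}
 \hat q_a(z)=(z-\gamma_0)\,\frac{\hat f_a(z)}{(z-w_a)(z-w_a')}.
\end{equation*}
We have $\hat q_a(\gamma_0)=0$, and $|\hat q_a(\gamma)|\leq C|\gamma|^{-1}|\hat f_a(\gamma)|$ at the other zeros. Thus $Q(q_a)=\oo(\eps(a))$ by~(\ref{eq:escape}). On the other hand, $\hat q_a(t)\to c\,\Xi(t)/(t-\gamma_0)$ for real $t\neq\gamma_0$, and so $\liminf\|q_a\|>0$ by Fatou's lemma. This contradicts $Q(q_a)\geq\eps(a)\|q_a\|^2$.
\end{proof}

\appendix

\section{Estimates for Bessel Functions}\label{app:bessel}
This appendix contains the estimates used in Section~\ref{sec:estimates}. For $Y>0$ and $\nu\in\C$ we have the classical formulas (see~\cite{Wa})
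\begin{gather}
 I_\nu(Y)=\sum_{l\geq0}\frac{(Y/2)^{2l+\nu}}{l!\,\Gamma(l+\nu+1)},\qquad K_\nu(Y)=K_{-\nu}(Y)=\frac12\int_\R e^{-Y\cosh x+\nu x}dx,\nonumber\\
 I_\nu(Y)K_{\nu+1}(Y)+I_{\nu+1}(Y)K_\nu(Y)=Y^{-1}.\label{eq:wronskian}
\end{gather}
Moving the line of integration to $\R\pm i\alpha$ gives
\begin{equation}\label{eq:K-shift}
 |K_\nu(Y)|\leq e^{-\alpha|\Im\nu|}K_{\Re\nu}(Y\cos\alpha),\qquad0\leq\alpha<\tfrac\pi2.
\end{equation}
We also recall that $K_0(y)\leq K_1(y)\leq y^{-1}$ for $y>0$, and that $K_\nu(y)=\OO(e^{-y})$ on $[1,\infty)$ for fixed real $\nu$.

\begin{lemma}\label{lem:bessel}
For $j\in\{0,1\}$, $Y\geq1$ and $t\in\R$,
\begin{equation*}
 |K_{j+it/2}(Y)|\leq C(1+|t|)e^{-\pi|t|/4},\qquad|I_{j+it/2}(Y)|\leq CYe^{\pi|t|/4}\big(e^{6Y/7}+e^{Y-|t|/6}\big).
\end{equation*}
\end{lemma}
\begin{proof}
The first bound is~(\ref{eq:K-shift}) with $\alpha=\frac\pi2-(1+|t|)^{-1}$. For the second one, put $L=\lfloor|t|/2\rfloor$. We have $|n+it/2|\geq\sqrt2\,n$ for $1\leq n\leq L$, and so
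\begin{equation*}
 |\Gamma(l+j+1+it/2)|\geq2^{\min(l,L)/2}\,l!\,|\Gamma(1+it/2)|.
\end{equation*}
The series for $I_\nu$ then gives
\begin{equation*}
 |I_{j+it/2}(Y)|\leq\frac Y{|\Gamma(1+it/2)|}\big(I_0(2^{-1/4}Y)+2^{-L/2}I_0(Y)\big).
\end{equation*}
It remains to use $|\Gamma(1+it/2)|^{-1}\leq Ce^{\pi|t|/4}$ and $I_0(y)\leq e^y$, together with $2^{-1/4}<\frac67$ and $\frac14\log2>\frac16$.
\end{proof}

\begin{lemma}\label{lem:contour}
There are an absolute constant $A_0>0$ and numbers $T_n\in(n,n+1)$ with the following property. Let $\Gamma_n$ be the boundary of the rectangle $|\Re z|\leq T_n$, $|\Im z|\leq2n+1$. For fixed $Y\geq1$ and $j\in\{0,1\}$, and for all large $n$,
\begin{equation*}
 \Big|\frac{K_{j+iz/2}(Y)}{\Xi(z)}\Big|\leq C_Y\,n^{A_0}\Big(\frac Y{2\pi}\Big)^{-|\Im z|/2},\qquad z\in\Gamma_n.
\end{equation*}
\end{lemma}
\begin{proof}
By~\cite[Theorem~9.7]{Ti} there is $A_1>0$ such that, for large $n$, we can find $T_n\in(n,n+1)$ with $|\zeta(x+iT_n)|\geq T_n^{-A_1}$ for $-1\leq x\leq2$. Given $z\in\Gamma_n$, choose $w=\pm iz$ so that $\Re w=|\Im z|$. Since $1/\zeta(s)$ is bounded for $\Re s\geq2$, we obtain
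\begin{equation}\label{eq:Xi-lower}
 |\Xi(z)|=|\xi(\tfrac12+w)|\geq C^{-1}n^{-A_1}\pi^{-\Re w/2}\,\big|\Gamma(\tfrac14+\tfrac w2)\big|.
\end{equation}

We have $K_{j+iz/2}=K_\nu$ with $\nu=\frac w2\pm j$. Here $\Re\nu\geq-1$, $\dist(\nu,\Z)\geq\frac12$, and $|\nu|$ is comparable to $n$. The identity $K_\nu=\frac\pi2(I_{-\nu}-I_\nu)/\sin\pi\nu$ and the reflection formula give
\begin{equation*}
 K_\nu(Y)=\frac12\sum_\pm\Gamma(\pm\nu)(Y/2)^{\mp\nu}\sum_{l\geq0}\frac{(Y/2)^{2l}}{l!\,(1\mp\nu)(2\mp\nu)\cdots(l\mp\nu)}.
\end{equation*}
The inner sums are bounded by $e^{Y^2/2}$. By Stirling's formula,
\begin{equation*}
 \Big|\frac{\Gamma(-\nu)}{\Gamma(\nu)}\Big|=\frac\pi{|\nu\sin\pi\nu|\,|\Gamma(\nu)|^2}\leq C\big(|\nu|/e\big)^{-2\Re\nu}.
\end{equation*}
Therefore, for large $n$,
\begin{equation*}
 |K_\nu(Y)|\leq C_Y\,n^2\,|\Gamma(\nu)|\,(Y/2)^{-\Re\nu}\leq C_Y\,n^3\,\big|\Gamma(\tfrac14+\tfrac w2)\big|\,(Y/2)^{-\Re w/2}.
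\end{equation*}
Dividing by~(\ref{eq:Xi-lower}) gives the result with $A_0=A_1+3$.
\end{proof}

\end{document}
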